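\documentclass{amsart}
\usepackage{amsmath,amssymb,mathtools}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sol}{\mathcal T}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\reach}{\rightsquigarrow}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Smooth flows that dissipate every passive scalar superexponentially}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the long time decay of a scalar with diffusivity $\kappa$ that is stirred by an incompressible flow on the torus.
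The Batchelor scale conjecture predicts that a uniformly smooth flow cannot produce faster than exponential decay.
Earlier counterexamples concern one specially prepared solution, and need four dimensions for the flow to be smooth.
In every dimension $d\ge2$ we construct a flow, with all space-time derivatives bounded uniformly in $\kappa\le 1$, under which \emph{every} solution decays superexponentially.
In fact the norm of the solution operator does.
The stream function has size $O(\kappa)$, and this order is optimal.
One flow can serve any countable set of diffusivities in $(0,1]$, while no bounded flow can serve a set of positive measure.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main result}
This paper constructs a smooth incompressible flow under which all passive scalars decay faster than any exponential.
The statements come first, and their relation to earlier work is discussed in Section~\ref{s:review}.

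Let $\T^d=(\R/2\pi\Z)^d$, let $u$ be a time dependent divergence-free vector field on $\T^d$, and consider
\begin{equation}\label{e:ad}
  \partial_t\theta+u\cdot\nabla\theta-\kappa\Delta\theta=0\,.
\end{equation}
We write $\dot L^2$ for the real, mean-zero, square integrable functions, and $\sol^{u,\kappa}_{s,t}\colon\dot L^2\to\dot L^2$ for the solution operator of~\eqref{e:ad} from time $s$ to time $t$.
It is a contraction.
Unlabelled norms are $L^2$ norms or the corresponding operator norms.
A \emph{stream function} of $u$ is a skew-symmetric matrix field $H$ with $u_i=\sum_j\partial_jH_{ji}$, and $\norm{H}_{L^\infty}$ is the supremum in space and time of its matrix norm.

Stirring creates small scales and diffusion removes them.
Batchelor~\cite{Bat59} identified the length, of order $\sqrt\kappa$, at which the two effects balance.
Miles and Doering~\cite{MD18} found numerically that even optimized stirring does not push a scalar below this length.
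The resulting \emph{Batchelor scale conjecture} says that if $u$ is regular, uniformly in time, then solutions of~\eqref{e:ad} decay at most exponentially, at a rate controlled by the norm of $u$.
A much weaker version allows the rate to depend on $\kappa$ and $u$ in any way, and only asks that \emph{some} solution decay at most exponentially.
We show that even this version is false, for smooth flows, in every dimension $d \geq 2$.

\begin{theorem}\label{t:main}
Let $d\ge2$.
There are constants $C_{l,n}$ and $c>0$, independent of $\kappa$, such that for every $\kappa>0$ there is a smooth, mean-zero, divergence-free field $u^\kappa$ on $[0,\infty)\times\T^d$ with the following properties.
\begin{enumerate}
\item \emph{(Uniform smoothness)} For all $l,n\ge0$,
\begin{equation}\label{e:smooth}
  \norm{\partial_t^l\nabla^nu^\kappa}_{L^\infty([0,\infty)\times\T^d)}\le C_{l,n}\,\kappa^{l+1}\,.
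\end{equation}
\item \emph{(Superexponential decay of all solutions)} For every $s\ge0$,
\begin{equation}\label{e:super}
  \lim_{t\to\infty}\frac1t\log\norm{\sol^{u^\kappa,\kappa}_{s,t}}=-\infty\,.
\end{equation}
\item \emph{(No enhanced dissipation)} For every $s\ge0$ and $0\le t\le c/\kappa$, we have $\norm{\sol^{u^\kappa,\kappa}_{s,s+t}}>1/2$.
\end{enumerate}
\end{theorem}

\begin{remark}
The proof uses compactness, and gives no explicit rate in~\eqref{e:super}.
Any rate is limited by the double exponential lower bound of Poon~\cite{Poo96}, and we do not know whether that bound is attained by smooth flows.
\end{remark}

Our perturbation estimates use the observation of Cooperman, Iyer, Rowan and Son~\cite{CIRS25} that diffusion measures a flow by the size of its stream function relative to $\kappa$.
They use it to hide rapidly oscillating shears from the dissipation time.
We use such shears as controls.
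A shear with a small stream function changes the solution operator very little, whatever its frequency.
Nevertheless, to first order, shears couple any two non-parallel Fourier modes.
This lets us cancel the slowly decaying components of a solution \emph{exactly}, and so keep the solution near an eigenfunction that would otherwise be unstable.

Small controls cannot carry a solution across a wide gap in the spectrum, and on $\T^2$ the gaps of the Laplacian are unbounded.
To cross them we use the steady flows $\kappa(a\sin x_2\,e_1+e_2)$.
For every $N$, as $a$ varies in the fixed interval $[0,24]$, these flows have a connected family of real decay rates that starts near $\kappa N^2$ and passes $\kappa(N+1)^2$.
Following this family, we move any one solution to arbitrarily high frequency.

It remains to treat all solutions at once.
For this we repeatedly steer whichever solution is currently the largest.
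Under any incompressible flow, $m$-dimensional volumes in $\dot L^2$ contract at a rate much larger than $m$.
We show that the repeated steering forces the operator norm to share in this contraction.

\subsection{The Batchelor scale}
The length scale of a nonzero solution is usually measured by
\[
  \ell(t)=\frac{\norm{\theta_t}_{H^{-1}}}{\norm{\theta_t}}\,,
  \qquad\text{where}\qquad
  \norm{\theta}_{H^{-1}}=\norm{\nabla\Delta^{-1}\theta}\,.
\]
The next result shows that $\ell$ need not have a positive lower bound for any initial data.
It also removes the dependence of the flow on $\kappa$, and gives time periodic examples.

\begin{corollary}\label{c:batchelor}
Let $d\ge2$.
\begin{enumerate}
\item For every countable set $\mathcal K\subset(0,1]$ there is one smooth divergence-free field $u$, with $\norm{\partial_t^l\nabla^nu}_{L^\infty}\le C_{l,n}$ for all $l,n$, such that~\eqref{e:super} holds, with $u$ in place of $u^\kappa$, for every $\kappa\in\mathcal K$.
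For these $\kappa$, every nonzero mean-zero solution satisfies
\begin{equation}\label{e:length}
  \lim_{t\to\infty}\frac1t\int_0^t\frac{ds}{\ell(s)^2}=\infty\,.
\end{equation}
\item For every $\kappa>0$ and $R<\infty$ there is a time periodic field $u$ satisfying~\eqref{e:smooth} for which $\sup_t e^{Rt}\norm{\sol^{u,\kappa}_{0,t}}<\infty$.
\end{enumerate}
\end{corollary}

In the second assertion the period depends on $R$ and $\kappa$.

\subsection{Sharpness}
By~\eqref{e:smooth}, the flow in Theorem~\ref{t:main} has a stream function of size at most $C\kappa$.
The constant $C$ cannot be small, and the set $\mathcal K$ in Corollary~\ref{c:batchelor} cannot have positive measure.

\begin{proposition}\label{p:sharp}
Let $u\in L^\infty([0,\infty)\times\T^d)$ be divergence-free.
\begin{enumerate}
\item If $u$ has a stream function with $\norm{H}_{L^\infty}\le\kappa/3$, then $\norm{\sol^{u,\kappa}_{0,t}}\ge e^{-3\kappa t/2}$ for all $t\ge0$.
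\item The set of $\kappa>0$ for which $t^{-1}\log\norm{\sol^{u,\kappa}_{0,t}}\to-\infty$ has Lebesgue measure zero.
\end{enumerate}
\end{proposition}

\subsection{Literature review}\label{s:review}
Upper bounds for solutions of~\eqref{e:ad} have been studied extensively, and we refer to~\cite{CZCIM24} for a survey.
Several chaotic flows are known to halve the $L^2$ norm in time $O(\abs{\log\kappa})$; see~\cite{BBPS21,CIS25,ELM25}.
In the opposite direction, \cite{CIRS25} constructs exponentially mixing flows for which this takes time of order $1/\kappa$.
We use the energy estimate behind that lower bound (see Lemma~\ref{l:compare}), but not the Harris theory by which they prove mixing.
Their theorem shows that mixing does not determine the dissipation time.
Theorem~\ref{t:main} shows that a long dissipation time does not limit the eventual decay rate.

Much less is known about lower bounds.
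For general bounded or Lipschitz flows, the available bound is doubly exponential~\cite{Poo96,MD18}.
Exponential lower bounds are known for some random flows.
For velocities solving the two dimensional stochastic Navier--Stokes equations, Hairer, Punshon-Smith, Rosati and Yoo~\cite{HPRY24} bound the decay rate by a negative power of $\kappa$.
Chemnitz and Chemnitz~\cite{CC25} obtain a bound uniform in $\kappa$ for a white in time model.

The closest earlier work is due to Rowan~\cite{Row25}.
He constructs a particular solution with double exponential decay for a bounded flow on $\T^2$, one with decay $e^{-ct^2}$ for a Lipschitz flow on $\T^3$, and one with some superexponential decay for a spatially smooth flow on $\T^4$.
The strategy of controlling a solution from one Fourier mode to the next comes from that paper.
Those results do not cover Lipschitz flows on $\T^2$ or smooth flows on $\T^3$, and in each dimension they leave open the decay of the slowest solution.
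Theorem~\ref{t:main} settles these questions, although it does not reproduce the explicit rates of~\cite{Row25}.
We are not aware of an earlier example of~\eqref{e:super} with a bounded velocity field.
The superexponential \emph{mixing} recently found by Bou-Rabee and Cooperman~\cite{BC26} is a different phenomenon, which concerns pure transport with the cost measured by the $L^1$ norm of $\nabla u$.

Superexponential decay for other equations goes back at least to Meshkov~\cite{Mes91}, and abstract parabolic equations all of whose solutions decay superexponentially appear in~\cite{EKZ13}.
Lowering a top Lyapunov exponent by exchanging directions that are not separated by a gap is an idea from~\cite{BV05,BM15}.
Our proof also adapts several classical tools: the controllability test of Fattorini and Hautus~\cite{Fat66,Hau69}, complex deformation~\cite{AC71}, the continuation argument of Rabinowitz~\cite{Rab71}, volume contraction estimates~\cite{CF85}, and the cone condition for inertial manifolds~\cite{FST88}.

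\subsection*{Plan of this paper}
In Section~\ref{s:proof} we describe the velocity fields that we use, and deduce Theorem~\ref{t:main} and Corollary~\ref{c:batchelor} from three results.
The first (Lemma~\ref{l:one}) makes one given solution decay quickly, and is proved in Section~\ref{s:one}.
The second (Proposition~\ref{p:all}) does the same for all solutions simultaneously, and is proved in Section~\ref{s:all}.
The third (Lemma~\ref{l:compare}) is an energy estimate, which we prove in Section~\ref{s:stream} together with Proposition~\ref{p:sharp}.

\section{Proof of Theorem~\ref{t:main}}\label{s:proof}

\subsection{Admissible velocity fields}
If $u^\kappa(t,x)=\kappa u(\kappa t,x)$, then
\begin{equation}\label{e:scale}
  \sol^{u^\kappa,\kappa}_{s,t}=\sol^{u,1}_{\kappa s,\kappa t}\,.
\end{equation}
We therefore work with $\kappa=1$ unless stated otherwise, and write $\sol^u_{s,t}=\sol^{u,1}_{s,t}$.

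Our flows are small perturbations of a few steady fields.
Let
\[
  b_a=a\sin x_2\,e_1+e_2\quad(0\le a\le24)\,,
  \qquad
  b_\circ=\sin x_2\sum_{i\ne2}e_i\,.
\]
The \emph{base fields} are $0$, the $b_a$, $b_\circ$, and their images under permutations of the coordinates.
Fix a function $\chi$ with $\chi=0$ on $(-\infty,1/3]$, $\chi=1$ on $[2/3,\infty)$, $\chi'>0$ in between, and $\abs{\chi^{(l)}}\le C^{l+1}(l!)^2$ for all $l$.
To \emph{switch} from $b$ to $b'$ means to use the field $(1-\chi(t))b+\chi(t)b'$ for $t\in[0,1]$.

We control all derivatives at once through the norm
\[
  \norm{u}_*=\sup_t\,\sup_{l\ge0}\frac1{(l!)^3}\sum_{k\in\Z^d}e^{\abs k}\abs{\partial_t^l\hat u(t,k)}\,.
\]
Choose $C_*$ so that every switch between base fields has norm at most $C_*-1$.

\begin{definition}
A smooth divergence-free field $u$ on $[0,S]\times\T^d$, with $S\ge1$, is \emph{admissible} if $\norm u_*\le C_*$.
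It \emph{goes from $b$ to $b'$} if $u=b$ near $t=0$ and $u=b'$ near $t=S$.
A \emph{block} of length $S$ is an admissible field on $[0,S]$ that goes from $0$ to $0$.
\end{definition}

Admissible fields with matching ends can be concatenated, and the result is admissible.
Our perturbations are taken from the real span $\mathcal W$ of the shears
\[
  \chi'(t)\,t^n\cos(q\cdot x)\,\xi
  \quad\text{and}\quad
  \chi'(t)\,t^n\sin(q\cdot x)\,\xi\,,
\]
where $n\ge0$, $q\in\Z^d\setminus\{0\}$, and $\xi\in\R^d$ is orthogonal to $q$.
Every $w\in\mathcal W$ has $\norm w_*<\infty$, and has a stream function bounded by $C\norm w_*$.
Adding $w$ to a switch gives an admissible field with the same ends, provided $\norm w_*\le1$.

\subsection{Proof of Theorem~\ref{t:main}}
Most of the work goes into making a single solution decay quickly.

\begin{lemma}\label{l:one}
For every $v\in\dot L^2$ and $R<\infty$ there is a block $u$, of some length $S$, such that $\norm{\sol^u_{0,S}v}\le e^{-RS}\norm v$.
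\end{lemma}

We then show that the block can be chosen independently of $v$.

\begin{proposition}\label{p:all}
For every $R<\infty$ there is a block $u$, of some length $S$, such that $\norm{\sol^u_{0,S}}\le e^{-RS}$.
\end{proposition}

All perturbation arguments rest on the following version of the energy estimate in~\cite[Section~4]{CIRS25}.

\begin{lemma}\label{l:compare}
Let $u$ and $w$ be bounded and divergence-free, and suppose $w$ has a stream function $H$ with $\norm H_{L^\infty}\le h$.
Let $v\in\dot L^2$ and $\theta_t=\sol^u_{0,t}v$.
Then, for all $t\ge0$,
\begin{gather}
  \label{e:first}
  \norm{\sol^{u+w}_{0,t}v-\theta_t}^2\le h^2\int_0^t\norm{\nabla\theta_s}^2\,ds\le h^2\norm v^2\,,\\
  \label{e:second}
  \Bigl\lVert\sol^{u+w}_{0,t}v-\theta_t+\int_0^t\sol^u_{s,t}(w_s\cdot\nabla\theta_s)\,ds\Bigr\rVert\le h^2\norm v\,.
\end{gather}
\end{lemma}

We assume these three results for now.

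\begin{proof}[Proof of Theorem~\ref{t:main}]
\emph{Step 1: Removing the mean.}
Let $u$ be a block from Proposition~\ref{p:all}, let $\bar u(t)$ be its spatial mean, and set $X(t)=\int_0^t\bar u$.
If $\theta$ solves~\eqref{e:ad}, then $\theta(t,x+X(t))$ solves~\eqref{e:ad} with the mean-zero velocity $u(t,x+X(t))-\bar u(t)$.
The new field vanishes near both ends, its solution operator has the same norm, and its derivatives are bounded by constants $C_{l,n}$ that depend only on $C_*$ and $d$.
Now rescale by~\eqref{e:scale}.
For every $\kappa$ and $R$ we obtain a mean-zero field on some interval $[0,S]$, which vanishes near both ends and satisfies~\eqref{e:smooth}, and whose solution operator at diffusivity $\kappa$ has norm at most $e^{-RS}$.
We call it a \emph{$(\kappa,R)$-piece}.

\smallskip
\emph{Step 2: Concatenation.}
Let $\kappa_1,\kappa_2,\dots$ be a sequence of diffusivities.
For the theorem we take them all equal to $\kappa$.
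Given $m\ge1$, choose a $(\kappa_i,2m^2)$-piece for each $i\le m$.
Repeat each piece so that the $m$ resulting fields have lengths within a factor of two of each other, and concatenate them to get a field $U_m$ of length $S_m$.
Each of the $m$ fields lasts at least $S_m/(2m)$, and all solution operators are contractions.
Hence
\[
  \norm{\sol^{U_m,\kappa_i}_{0,S_m}}\le e^{-mS_m}\qquad\text{for all } i\le m\,.
\]

Choose integers $r_m$ with $r_mS_m\ge S_{m+1}+\sum_{j<m}r_jS_j$.
Let $u$ consist of successive stages, where stage $m$ is made of $r_m$ copies of $U_m$.
Fix $i$ and $s$.
Suppose that $m\ge i$, that stage $m$ starts after time $s$, and that $t$ lies in stage $m+1$.
Then the complete copies of $U_m$ and $U_{m+1}$ contained in $[s,t]$ have total length at least $t/2$.
Thus $\norm{\sol^{u,\kappa_i}_{s,t}}\le e^{-mt/2}$.
This proves~\eqref{e:super}, and~\eqref{e:smooth} is inherited from the pieces.

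\smallskip
\emph{Step 3: Short times.}
By~\eqref{e:scale} we may assume $\kappa=1$.
The field $u$ has the stream function $H_{ji}=\Delta^{-1}(\partial_ju_i-\partial_iu_j)$, which is bounded by a constant $h$ depending only on $d$.
Apply~\eqref{e:first} to compare the flow $u$ with the zero flow, with initial data $\sin x_1$ at time $s$.
This gives $\norm{\sol^u_{s,s+t}}\ge e^{-t}-h\sqrt t$, which exceeds $1/2$ when $t$ is small.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:batchelor}]
For the second assertion, extend a $(\kappa,R)$-piece periodically.
For the first, apply Step~2 to an enumeration of $\mathcal K$.
To obtain~\eqref{e:length}, recall that a nonzero solution never vanishes~\cite{Poo96}.
Testing~\eqref{e:ad} against $-\Delta^{-1}\theta$ and integrating by parts gives
\[
  \frac{d}{dt}\log\norm{\theta_t}_{H^{-1}}\ge-\frac{\kappa}{\ell(t)^2}-\norm{\nabla u}_{L^\infty}\,.
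\]
Since $\norm{\theta_t}_{H^{-1}}\le\norm{\theta_t}$, integrating in time and using~\eqref{e:super} yields~\eqref{e:length}.
\end{proof}

\section{Fast decay of one solution (Lemma~\ref{l:one})}\label{s:one}

We will show that any solution can be brought close to a plane wave of frequency $1$, and that a plane wave of frequency $N$ can be brought close to one of frequency $N+1$.

\subsection{Notation and preliminaries}
For a base field $b$, let $A_b=\Delta-b\cdot\nabla$.
This operator has compact resolvent and generates an analytic semigroup on $\dot L^2$.
If $-\nu$ is an eigenvalue, we call $\re\nu$ its \emph{rate}.
Only finitely many eigenvalues have rate below any given $\Lambda$.
Suppose $\Lambda$ is not a rate, and let $\Pi$ be the Riesz projection onto these eigenvalues.
Then $\Pi$ is real, has finite rank, and
\begin{equation}\label{e:fast}
  \norm{e^{tA_b}(1-\Pi)}\le Ce^{-\Lambda t}\qquad\text{for all }t\ge0\,.
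\end{equation}
When $b=b_a$ we write $A_a$ and $\Pi_a$.
By~\eqref{e:first}, the map $a\mapsto e^{A_a}$ is norm continuous.
So if $\Lambda$ is not a rate of $A_a$, then it is not a rate of $A_{a'}$ for $a'$ near $a$, and $\Pi_{a'}\to\Pi_a$ in norm as $a'\to a$.
We refer to~\cite{Kat76} for the perturbation theory of isolated eigenvalues.

The operator $A_a$ preserves the Fourier modes in $x_1$.
Indeed,
\[
  A_a\bigl(e^{iNx_1}f(x_2)\bigr)=-e^{iNx_1}\bigl(N^2f+L_{Na}f\bigr)(x_2)\,,
\]
where $L_G$ is the operator on complex valued functions of $y\in\T$ defined by
\[
  L_Gf=-f''+f'+iG\sin y\,f\,.
\]
If $N\ge1$ and $L_{Na}f=\lambda f$ with $\lambda$ \emph{real} and $f \neq 0$, then
\begin{equation}\label{e:Theta}
  \Theta_f=\re\bigl(e^{iNx_1}f(x_2)\bigr)
  \quad\text{satisfies}\quad
  A_a\Theta_f=-\mu\Theta_f\,,\quad \mu=N^2+\lambda\,.
\end{equation}

\begin{definition}
Let $b,b'$ be base fields, and let $v,v'\in\dot L^2$ be nonzero.
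We write $(b,v)\reach(b',v')$ if for every $\epsilon>0$ there are $c>0$ and an admissible field $u$ on some interval $[0,S]$, going from $b$ to $b'$, such that $\norm{c\,\sol^u_{0,S}v-v'}<\epsilon$.
\end{definition}

Since solution operators are linear and bounded, this relation is transitive.

\subsection{Real eigenvalues of $L_G$}
Every eigenfunction of $L_G$ extends to an entire, $2\pi$-periodic function.
Every eigenvalue has nonnegative real part, because $\re\langle L_Gf,f\rangle=\norm{f'}^2$.
Moreover, $L_G$ commutes with the antilinear involution $f(y)\mapsto\overline{f(y+\pi)}$.
So non-real eigenvalues occur in conjugate pairs of equal algebraic multiplicity.

The operator $L_0$ is normal, with the simple eigenvalues $n^2+in$, $n\in\Z$.
Hence for $0\le G<1/4$ the operator $L_G$ has exactly one eigenvalue $\lambda_0(G)$ of modulus less than $1/4$.
It is simple, and therefore real.
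Every other eigenvalue is non-real and has real part at least $3/4$.
(The constant drift in $b_a$ was included to make these eigenvalues non-real.)
For large $G$, on the other hand, there are no small real eigenvalues.

\begin{lemma}\label{l:real}
If $G\ge0$, then every real eigenvalue $\lambda$ of $L_G$ satisfies $\lambda\ge G/4-1$.
\end{lemma}

\begin{proof}
Let $f$ be an eigenfunction.
For real $y$, set $z(y)=y-\frac i4\cos y$ and $F(y)=f(z(y))$.
Then $F$ is periodic, is not identically zero, and satisfies
\[
  -\frac1{z'}\Bigl(\frac{F'}{z'}\Bigr)'+\frac{F'}{z'}+iG\sin z\,F=\lambda F\,,
  \qquad z'=1+\frac i4\sin y\,.
\]
Multiply by $\overline{z'}\,\overline F$, integrate by parts, and take real parts.
Since $\lambda$ is real and $\re z'=1$, we obtain
\begin{multline*}
  \lambda\norm F^2=\int\re\Bigl(\frac{\overline{z'}}{(z')^2}\Bigr)\abs{F'}^2
  +\re\int\Bigl[\frac1{z'}\Bigl(\frac{\overline{z'}}{z'}\Bigr)'+\frac{\overline{z'}}{z'}\Bigr]F'\,\overline F\\
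  +G\int\re\bigl(i\,\overline{z'}\sin z\bigr)\abs F^2\,.
\end{multline*}
With $\sigma=\frac14\sin y$, the first coefficient equals $(1-3\sigma^2)/(1+\sigma^2)^2$, which is at least $7/10$.
The square bracket has modulus at most $3/2$, because $\abs{z'}\ge1$ and $\abs{z''}\le1/4$.
Finally,
\[
  \re\bigl(i\,\overline{z'}\sin z\bigr)
  =\cos y\,\sinh\Bigl(\frac{\cos y}4\Bigr)+\frac{\sin^2y}4\cosh\Bigl(\frac{\cos y}4\Bigr)\ge\frac14\,.
\]
The lemma follows from the inequality $\frac7{10}\abs{F'}^2-\frac32\abs{F'}\abs F\ge-\abs F^2$.
\end{proof}

A parity argument now shows that the real eigenvalue cannot disappear as $G$ grows.

\begin{lemma}\label{l:continuum}
Let $N\ge1$ and $0<a_1<1/(4N)$.
Let $\mathcal Z\subset\R^2\times L^2(\T)$ be the set of triples $(a,\lambda,f)$ with
\[
  a_1\le a\le24\,,\qquad 0\le\lambda\le2N+2\,,\qquad\norm f=1\,,\qquad L_{Na}f=\lambda f\,.
\]
Then $\mathcal Z$ has a connected subset that contains every triple with $a=a_1$, and also a triple with $\lambda=2N+2$.
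\end{lemma}

\begin{proof}
By elliptic regularity $\mathcal Z$ is compact.
Let $\mathcal Y$ be its projection to the $(a,\lambda)$ plane.
The only point of $\mathcal Y$ with $a=a_1$ is $y_1=(a_1,\lambda_0(Na_1))$.
The fibers of $\mathcal Z\to\mathcal Y$ are unit spheres of complex vector spaces, so they are connected.
It follows that the preimage of a compact connected subset of $\mathcal Y$ is connected.
Thus it suffices to show that the component of $y_1$ in $\mathcal Y$ meets the line $\lambda=2N+2$.

Suppose it does not.
Since $\mathcal Y$ is compact, there is then a set $K\ni y_1$ that is both open and closed in $\mathcal Y$, and misses this line.
Let $n(a)$ be the total algebraic multiplicity of the eigenvalues $\lambda$ of $L_{Na}$ with $(a,\lambda)\in K$.
We claim that the parity of $n$ is locally constant.

To see this, fix $a$, and surround the eigenvalues counted by $n(a)$ with small disjoint discs centered at them, whose closures contain no other eigenvalues.
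Let $a'$ be near $a$.
Because $K$ is open and closed in $\mathcal Y$, the eigenvalues counted by $n(a')$ are exactly the real eigenvalues of $L_{Na'}$ in these discs.
The total multiplicity in the discs is still $n(a)$, and the non-real eigenvalues contribute an even number.
This proves the claim.

However, $n(a_1)=1$, while $n(24)=0$ by Lemma~\ref{l:real}, since $6N-1>2N+2$.
This is a contradiction.
\end{proof}

\subsection{Steering near an eigenfunction}
We next show that, near the eigenfunctions~\eqref{e:Theta}, small shears control any finite number of slow modes.
The key fact is that no adjoint eigenfunction is invisible to all shears.

\begin{lemma}\label{l:hautus}
Let $a>0$, and let $\Theta=\Theta_f$ be as in~\eqref{e:Theta}.
Let $\psi$ be a complex valued mean-zero function with $(\Delta+b_a\cdot\nabla)\psi=-\nu\psi$ for some $\nu\in\mathbb C$.
If
\begin{equation}\label{e:invisible}
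  \int_{\T^d}\psi\,w\cdot\nabla\Theta\,dx=0
\end{equation}
for every mean-zero divergence-free trigonometric polynomial $w$, then $\psi=0$.
\end{lemma}

\begin{proof}
By~\eqref{e:invisible} the field $\psi\nabla\Theta$ is curl free, and so
\begin{equation}\label{e:wedge}
  \partial_i\psi\,\partial_j\Theta=\partial_j\psi\,\partial_i\Theta\qquad\text{for all }i,j\,.
\end{equation}
As $\partial_1\Theta\ne0$ on a dense set, $\psi$ depends only on $x_1$ and $y=x_2$.
Write $\psi=\sum_Ke^{iKx_1}g_K(y)$.
Then
\begin{equation}\label{e:g}
  -g_K''-g_K'-iKa\sin y\,g_K=(\nu-K^2)g_K\,.
\end{equation}
Testing against $\overline{g_K}$ shows that $g_K=0$ when $K^2>\re\nu$, so the sum is finite.
If only $K=0$ occurs, then~\eqref{e:wedge} shows that $\psi$ is constant, and hence zero.

Otherwise, after replacing $\psi$ with $\overline\psi$ if necessary, the largest $K$ with $g_K\ne0$ is positive.
Write $g=g_K$, $\tau=K/N$ and $G=Na$.
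The coefficient of $e^{i(K+N)x_1}$ in~\eqref{e:wedge} gives $Kgf'=Ng'f$.
Thus the periodic meromorphic function $p=f'/f$ satisfies $g'/g=\tau p$.
In terms of $p$, the equation for $f$ and equation~\eqref{e:g} read
\begin{align}
  \label{e:riccati}
  -p'-p^2+p+iG\sin y&=\lambda\,,\\
  \notag
  -p'-\tau p^2-p-iG\sin y&=(\nu-K^2)/\tau\,.
\end{align}
Subtracting, we see that $(\tau-1)p^2+2p+2iG\sin y$ is constant.
Hence $p$ has no poles.
As a function of $\zeta=e^{iy}$, it is holomorphic on $\mathbb C\setminus\{0\}$ and bounded by $C(\abs\zeta+\abs\zeta^{-1})$.
Therefore $p=p_1\zeta+p_0+p_{-1}\zeta^{-1}$.
The coefficient of $\zeta^2$ in~\eqref{e:riccati} gives $p_1=0$, and then the coefficient of $\zeta$ gives $G=0$.
This contradicts $a>0$.
\end{proof}

\begin{lemma}\label{l:steer}
Let $0<a\le24$, and let $\Theta=\Theta_f$ and $\mu$ be as in~\eqref{e:Theta}.
Define the projections $\Pi_{a'}$ using a fixed $\Lambda>\mu$ that is not a rate of $A_a$.
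Then there is $\delta>0$ with the following property.
Suppose that $a',a''\in[0,24]$, $v\in\dot L^2$ and $z\in\Ran\Pi_{a''}$ satisfy
\[
  \abs{a'-a}+\abs{a''-a}+\norm{v-\Theta}+\norm{z-e^{-\mu}\Theta}<\delta\,.
\]
Then there is an admissible field $u$ on $[0,1]$, going from $b_{a'}$ to $b_{a''}$, such that
\[
  \Pi_{a''}\sol^u_{0,1}v=z\,.
\]
\end{lemma}

\begin{proof}
Define the linear map $D\colon\mathcal W\to\Ran\Pi_a$ by
\[
  Dw=-\Pi_a\int_0^1e^{-\mu t}e^{(1-t)A_a}(w_t\cdot\nabla\Theta)\,dt\,.
\]
We first show that $D$ is onto.
If it is not, then some nonzero $\psi_0\in\Ran\Pi_a^*$ is orthogonal to its range.
Let $w$ be a mean-zero divergence-free trigonometric polynomial.
Since $\Ran\Pi_a^*$ is finite dimensional and invariant under $A_a^*$, the function
\[
  t\mapsto e^{-\mu t}\bigl\langle e^{(1-t)A_a^*}\psi_0,\,w\cdot\nabla\Theta\bigr\rangle
\]
is entire.
It is orthogonal on $[0,1]$ to $\chi'(t)t^n$ for every $n$, so it vanishes identically.
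Thus every element of the complex span of $\{(A_a^*)^n\psi_0 : n\ge0\}$ satisfies~\eqref{e:invisible}.
This span contains an eigenfunction of $A_a^*=\Delta+b_a\cdot\nabla$, which contradicts Lemma~\ref{l:hautus}.

Choose a finite dimensional subspace $W\subset\mathcal W$ that $D$ maps isomorphically onto $\Ran\Pi_a$.
Let $u_0$ be the switch from $b_{a'}$ to $b_{a''}$, and define
\[
  \Psi(w)=\Pi_a\bigl(\Pi_{a''}\sol^{u_0+w}_{0,1}v-z\bigr)\,,\qquad w\in W\,.
\]
By~\eqref{e:first}, $\Psi$ is continuous.
We use~\eqref{e:first} again to replace $u_0$ with $b_a$, and then apply~\eqref{e:second}.
This gives
\[
  \norm{\Psi(w)-Dw}\le C\norm w_*^2+o(1)\qquad\text{as }\delta\to0\,,
\]
uniformly for $\norm w_*\le1$.
Choose first $r\in(0,1)$ and then $\delta$ small.
The map $w\mapsto w-D^{-1}\Psi(w)$ then sends the closed ball of radius $r$ in $W$ into itself.
By Brouwer's theorem, $\Psi(w)=0$ for some $w$ in this ball.
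For small $\delta$ we also have $\norm{\Pi_a-\Pi_{a''}}<1$, so $\Pi_a$ is injective on $\Ran\Pi_{a''}$.
Hence $u=u_0+w$ has the desired properties.
\end{proof}

\subsection{Raising the frequency}
A \emph{plane wave of frequency $N$} is a function of the form $\cos(Nx_j-\phi)$.

\begin{lemma}\label{l:start}
For every nonzero $v\in\dot L^2$ there is a plane wave $v'$ of frequency $1$ such that $(0,v)\reach(0,v')$.
\end{lemma}

\begin{proof}
Choose $k$ with $\hat v(k)\ne0$.
After permuting the coordinates we may assume that $k$ is not parallel to $e_2$.
We first find a block after which the Fourier coefficient at $e_2$ is nonzero.
If $\hat v(e_2)\ne0$, the zero block will do.
Otherwise, let $q=e_2-k$, and choose $\xi\perp q$ with $\xi\cdot k\ne0$.
For the complex field $w=\chi'(t)e^{iq\cdot x}\xi$, the coefficient at $e_2$ of $\int_0^1e^{(1-t)\Delta}(w_t\cdot\nabla e^{t\Delta}v)\,dt$ is
\[
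  i(\xi\cdot k)\,\hat v(k)\int_0^1\chi'(t)\,e^{-(1-t)-\abs k^2t}\,dt\ne0\,.
\]
So this coefficient is also nonzero for one of the real and imaginary parts of $w$.
By~\eqref{e:second}, a small multiple of that part is the required block.

Now switch from $0$ to $b_\circ$, and keep $b_\circ$ for a long time.
The equation decouples according to the frequency $k'=(k_i)_{i\ne2}$.
The part with $k'=0$ solves the heat equation in $x_2$.
It therefore equals $ce^{-t}\cos(x_2-\phi)+O(e^{-4t})$ for some $c>0$.
The part with $\abs{k'}^2\ge2$ is $O(e^{-2t})$.
When $\abs{k'}=1$, an eigenfunction $e^{ik'\cdot x}g(x_2)$ of $A_{b_\circ}$ has rate $1+\norm{g'}^2/\norm g^2$.
This exceeds $1$, because a constant $g$ does not give an eigenfunction.
So this part is $o(e^{-t})$.

We conclude that $e^t$ times the solution converges to $c\cos(x_2-\phi)$.
Switching from $b_\circ$ back to $0$ only multiplies this function by a positive constant.
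\end{proof}

\begin{lemma}\label{l:climb}
Let $v=\cos(Nx_1-\phi)$ with $N\ge1$.
There are $a\in(0,24]$, a nonzero $f$ with $L_{Na}f=(2N+2)f$, and a plane wave $v'$ of frequency $N+1$, such that
\[
  (0,v)\reach(b_a,\Theta_f)\reach(0,v')\,.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: Reaching the slowest eigenfunction.}
Let $a_1>0$ be small, and switch from $0$ to $b_{a_1}$.
At time $1$ the solution has the form $\re(e^{iNx_1}g(x_2))$.
Comparing with the flow $\chi(t)e_2$ by~\eqref{e:first}, we see that $g$ tends to a nonzero constant as $a_1\to0$.
The Riesz projection of $L_{Na_1}$ for the eigenvalue $\lambda_0(Na_1)$ tends to the projection onto constants.
So we can fix $a_1<1/(4N)$ for which this projection of $g$ is nonzero.
All other eigenvalues of $L_{Na_1}$ have larger real part.
Keeping the field $b_{a_1}$ for a long time therefore shows that $(0,v)\reach(b_{a_1},\Theta_{f_1})$, for some triple $(a_1,\lambda_0(Na_1),f_1)$ in the set $\mathcal Z$ of Lemma~\ref{l:continuum}.

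\smallskip
\emph{Step 2: Following the real eigenvalues.}
Let $(a,\lambda,f)\in\mathcal Z$, and take $\mu$, $\Lambda$ and $\delta$ as in Lemma~\ref{l:steer}.
Let $(a',\lambda',f_{\mathrm{in}})$ and $(a'',\lambda'',f_{\mathrm{out}})$ be two points of $\mathcal Z$ that are sufficiently close to $(a,\lambda,f)$.
Then $\mu''=N^2+\lambda''$ is less than $\Lambda$, and so $z=e^{-\mu}\Theta_{f_{\mathrm{out}}}$ lies in $\Ran\Pi_{a''}$.
By Lemma~\ref{l:steer} we can steer $\Theta_{f_{\mathrm{in}}}$ to a function $\theta$ with $\Pi_{a''}\theta=z$.
By~\eqref{e:fast}, $e^{\mu''t}e^{tA_{a''}}\theta\to z$ as $t\to\infty$.
Hence
\[
  (b_{a'},\Theta_{f_{\mathrm{in}}})\reach(b_{a''},\Theta_{f_{\mathrm{out}}})\,.
\]

Thus being reachable in both directions is an equivalence relation on $\mathcal Z$ whose classes are open.
Every connected subset of $\mathcal Z$ lies in one class.
Lemma~\ref{l:continuum} and Step~1 now give $(0,v)\reach(b_a,\Theta_f)$ for some $(a,2N+2,f)\in\mathcal Z$.

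\smallskip
\emph{Step 3: Passing to a plane wave.}
The rate of $\Theta_f$ is $\mu=(N+1)^2+1$.
The functions $e^{\pm i(N+1)x_2}$ are also eigenfunctions of $A_a$, and they have the smaller rate $(N+1)^2$.
By Lemma~\ref{l:steer}, for small $\epsilon>0$ we can steer $\Theta_f$ to a function $\theta$ with
\[
  \Pi_a\theta=e^{-\mu}\Theta_f+\epsilon\cos((N+1)x_2)\,.
\]
Using~\eqref{e:fast}, we find
\[
  e^{(N+1)^2t}e^{tA_a}\theta-\epsilon\cos\bigl((N+1)(x_2-t)\bigr)\to0\qquad\text{as }t\to\infty\,.
\]
Taking $t\in2\pi\mathbb N$ shows that $(b_a,\Theta_f)\reach(b_a,\cos((N+1)x_2))$.
Switching from $b_a$ to $0$ only translates this plane wave and multiplies it by a positive constant.
\end{proof}

\subsection{Completing the proof of Lemma~\ref{l:one}}
\begin{proof}[Proof of Lemma~\ref{l:one}]
We may assume $v\ne0$.
Choose $N\ge1$ with $N^2>R$.
Admissibility is invariant under permutations of the coordinates.
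So we may apply Lemma~\ref{l:start} once, and Lemma~\ref{l:climb} repeatedly.
After a permutation of the coordinates this gives $(0,v)\reach(b_a,\Theta_f)$, where $a>0$ and $\Theta_f$ has rate $\mu>N^2$.

Take $\Lambda$ and $\delta$ from Lemma~\ref{l:steer}.
First steer a positive multiple of $v$ to within $\delta$ of $\Theta_f$, and then apply that lemma with $z=e^{-\mu}\Theta_f$.
We obtain an admissible field $u$ on some interval $[0,S_0]$, going from $0$ to $b_a$, for which $\Pi_a\sol^u_{0,S_0}v$ is a multiple of $\Theta_f$.

Now keep the field $b_a$ for a time $t$, and then switch to $0$.
This produces a block of length $S=S_0+t+1$.
By~\eqref{e:fast}, the solution at time $S$ has norm at most $Ce^{-\mu t}$, where $C$ does not depend on $t$.
Since $\mu>R$, this is at most $e^{-RS}\norm v$ when $t$ is large.
\end{proof}

\section{From one solution to all solutions (Proposition~\ref{p:all})}\label{s:all}

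For a compact operator $X$ on $\dot L^2$, with singular values $\sigma_1\ge\sigma_2\ge\cdots$, we write
\[
  \pi_k(X)=\norm{\wedge^kX}=\sigma_1\cdots\sigma_k\,.
\]
Let $\gamma_1\le\gamma_2\le\cdots$ be the eigenvalues of $-\Delta$ on $\dot L^2$, repeated according to multiplicity.

\begin{lemma}\label{l:wedge}
Let $X\ne0$ be compact, and let $T=\sol^u_{0,S}$ for a block $u$ of length $S$.
Let $e$ and $v$ be unit vectors with $Xe=\norm Xv$.
Then, for every $k\ge1$,
\begin{align}
  \label{e:volume}
  \pi_k(TX)&\le e^{-(\gamma_1+\dots+\gamma_k)S}\,\pi_k(X)\,,\\
  \label{e:exchange}
  \pi_k(TX)&\le\norm{Tv}\,\pi_k(X)+\frac{\pi_{k+1}(X)}{\pi_1(X)}\,.
\end{align}
\end{lemma}

\begin{proof}
Identify $\wedge^k\dot L^2$ with the antisymmetric functions of $(x^1,\dots,x^k)\in(\T^d)^k$ that have mean zero in each variable.
On this space, $\wedge^kT$ is the solution operator of~\eqref{e:ad} with the divergence-free velocity $(u(t,x^1),\dots,u(t,x^k))$.
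The smallest eigenvalue of $-\Delta$ on this space is $\gamma_1+\dots+\gamma_k$.
So the energy identity gives~\eqref{e:volume}.

For~\eqref{e:exchange}, note that $e$ is a top singular vector of $X$.
The restriction of $X$ to $e^\perp$ therefore has singular values $\sigma_2,\sigma_3,\dots$.
Decompose orthogonally
\[
  \wedge^k\dot L^2=\bigl(e\wedge(\wedge^{k-1}e^\perp)\bigr)\oplus\wedge^ke^\perp\,.
\]
Since $T$ is a contraction, $\wedge^k(TX)$ has norm at most $\sigma_1\norm{Tv}\,\sigma_2\cdots\sigma_k$ on the first summand, and at most $\sigma_2\cdots\sigma_{k+1}$ on the second.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:all}]
We may assume $R>0$.
Since $\gamma_k\to\infty$, we can choose $m$ with $\gamma_1+\dots+\gamma_m\ge mR$.
Set $M=mR+1$.

\smallskip
\emph{Step 1: A uniform bound on the length.}
We claim that there is $S_*<\infty$ such that every unit vector $v$ admits a block $u$, of length $S\le S_*$, with
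\begin{equation}\label{e:uniform}
  \norm{\sol^u_{0,S}v}\le e^{-MS}\,.
\end{equation}
Indeed, the image $Q$ of the closed unit ball under $e^\Delta$ is compact, and its elements have norm less than $1$.
By Lemma~\ref{l:one} with rate $2M$, each $v'\in Q$ admits a block $u'$, of some length $S'\ge1$, with
\[
  \norm{\sol^{u'}_{0,S'}v'}<e^{-M(S'+1)}\,.
\]
For a fixed block this is an open condition on $v'$, so finitely many blocks suffice for all of $Q$.
Preceding each of them by one unit of time with zero velocity proves the claim.

\smallskip
\emph{Step 2: Steering the largest solution.}
We build a sequence of longer and longer blocks, starting with the zero block of length $1$.
Suppose that the current block has length $t$ and solution operator $X$.
Then $X$ is compact, and if $X=0$ we are done.
Otherwise, take $v$ as in Lemma~\ref{l:wedge}, and append a block that satisfies~\eqref{e:uniform} for this $v$.
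Let $S\in[1,S_*]$ be the length of the appended block, and let $T$ be its solution operator.

For $1\le k\le m$, define
\[
  p_k=e^{kRt}\pi_k(X)\,,\qquad p_k'=e^{kR(t+S)}\pi_k(TX)\,.
\]
Also let $E=e^{mRS_*}$ and $B=E(2E)^m$.
We show by induction that $p_k\le B$ for all $k\le m$.
For the first block we have $p_k\le e^{mR}\le B$.

Assume now that $p_k\le B$ for all $k\le m$.
By~\eqref{e:volume} and the choice of $m$, we have $p_m'\le p_m\le B$.
For $k<m$ we consider two cases.

\smallskip
\emph{Case I: $p_1\le2E$.}
Since $T$ is a contraction and $\pi_k\le\pi_1^k$, we get
\[
  p_k'\le Ep_k\le Ep_1^k\le B\,.
\]

\emph{Case II: $p_1>2E$.}
By~\eqref{e:uniform}, $e^{kRS}\norm{Tv}\le e^{-S}\le1/2$.
So~\eqref{e:exchange} gives
\[
  p_k'\le\frac{p_k}2+\frac{E\,p_{k+1}}{p_1}\le\frac B2+\frac B2=B\,.
\]

This completes the induction.
Taking $k=1$, we have produced blocks of arbitrarily large length $t$ with $\norm X\le Be^{-Rt}$, where $B$ is independent of $t$.
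For large $t$ this is at most $e^{-Rt/2}$.
Since $R$ was arbitrary, the proposition follows.
\end{proof}

\section{Flows with a small stream function (Lemma~\ref{l:compare} and Proposition~\ref{p:sharp})}\label{s:stream}

If $H$ is a stream function of $w$, then skew-symmetry gives
\begin{equation}\label{e:divform}
  w\cdot\nabla\theta=\dv(H\nabla\theta)\,.
\end{equation}
As in~\cite{CIRS25}, this lets us treat advection as a perturbation of diffusion.

\begin{proof}[Proof of Lemma~\ref{l:compare}]
Suppose $\partial_t\zeta+b\cdot\nabla\zeta-\Delta\zeta=\dv F$, where $b$ is bounded and divergence-free and $\zeta_0=0$.
Testing against $\zeta$ and using Young's inequality gives
\begin{equation}\label{e:energy}
  \norm{\zeta_t}^2+\int_0^t\norm{\nabla\zeta_s}^2\,ds\le\int_0^t\norm{F_s}^2\,ds\,.
\end{equation}
By~\eqref{e:divform}, the difference $\zeta_t=\sol^{u+w}_{0,t}v-\theta_t$ solves such an equation with $b=u+w$ and $F=-H\nabla\theta$.
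Since $\int_0^t\norm{\nabla\theta_s}^2\,ds\le\norm v^2/2$, this proves~\eqref{e:first}.
It also shows that $\int_0^t\norm{\nabla\zeta_s}^2\,ds\le h^2\norm v^2$.
The function inside the norm in~\eqref{e:second} solves the same type of equation, with $b=u$ and $F=-H\nabla\zeta$.
A second application of~\eqref{e:energy} proves~\eqref{e:second}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:sharp}]
For the first assertion we may assume $\kappa=1$, by~\eqref{e:scale}.
Let $\theta_0=\sin x_1$.
Write $\theta=p+q$, where $p$ consists of the Fourier modes with $\abs k=1$.
Then $\norm{\nabla p}=\norm p$ and $\norm{\nabla q}^2\ge2\norm q^2$.
Using~\eqref{e:divform} and $\norm H_{L^\infty}\le1/3$, we compute
\begin{align*}
  \frac12\frac d{dt}\bigl(\norm p^2-\norm q^2\bigr)
  &=-\norm p^2+\norm{\nabla q}^2+2\int_{\T^d}\nabla p\cdot H\nabla q\,dx\\
  &\ge-\frac{13}9\norm p^2+\frac34\norm{\nabla q}^2
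  \ge-\frac32\bigl(\norm p^2-\norm q^2\bigr)\,.
\end{align*}
Hence $\norm{\theta_t}^2\ge\norm{p_t}^2-\norm{q_t}^2\ge e^{-3t}\norm{\theta_0}^2$, as claimed.

For the second assertion, we remove the mean of $u$ as in Step~1 of the proof of Theorem~\ref{t:main}.
Then $u$ has a bounded stream function $H$.
For complex $\kappa$ with $\re\kappa>0$, equation~\eqref{e:ad} is still well posed, and its solution operator is a contraction on complex valued mean-zero functions.
Changing $\kappa$ to $\kappa'$ adds the source term $\dv((\kappa'-\kappa)\nabla\theta)$.
So the argument used for Lemma~\ref{l:compare} shows that the solution operator is holomorphic in $\kappa$.
The functions
\[
  \varphi_n(\kappa)=\frac1n\log\norm{\sol^{u,\kappa}_{0,n}}\,,\qquad n\in\mathbb N\,,
\]
are therefore subharmonic and nonpositive on the right half plane.

Suppose that $\varphi_n\to-\infty$ on a subset of $(0,\infty)$ of positive measure.
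By Egorov's theorem, the convergence is uniform on a compact set $K\subset(0,\infty)$ of positive measure.
Choose $\kappa_0>\max K$ with $\kappa_0\ge3\norm H_{L^\infty}$.
Since $K$ is not polar, its harmonic measure $\omega$ in $\{\re\kappa>0\}\setminus K$, seen from $\kappa_0$, is positive.
The two constant theorem~\cite[Section~4.3]{Ran95} gives
\[
  \varphi_n(\kappa_0)\le\omega\sup_K\varphi_n\to-\infty\,.
\]
But $\varphi_n(\kappa_0)\ge-3\kappa_0/2$ by the first assertion.
This contradiction concludes the proof.
\end{proof}

\end{document}
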